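\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{innerthm}{Theorem \thmref}
\newenvironment{mythm}[1]{\def\thmref{#1}\begin{innerthm}}{\end{innerthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sF}{\mathscr F}
\newcommand{\sK}{\mathscr K}
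\newcommand{\sQ}{\mathscr Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\uO}{\underline\Omega}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\pH}{{}^{\mathrm p}\!\mathcal H}
\newcommand{\tb}{\widetilde b}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\lcd}{lcd}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\im}{im}

\begin{document}
\title{Higher Du Bois Pairs and the Topology of Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Betti numbers of the complex link of an arbitrary singular point by the invariants that compare K\"ahler differentials with the Du Bois complex, and prove the same kind of inequality for pairs with smooth interior. We deduce a characteristic zero Peskine--Szpiro theorem for higher Du Bois pairs and a local Lefschetz theorem for strict-$m$-Du Bois singularities. In particular, for $m\ge1$ the latter satisfy Serre's condition $S_{m+1}$.
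\end{abstract}

\maketitle

\section{Introduction}

A singular point of a complex variety has invariants of two kinds. The topological ones come from its link, and they govern Lefschetz theorems and the vanishing of local cohomology. The coherent ones come from the Du Bois complex \cite{DB81}, and they measure how far K\"ahler differentials are from computing it. For local complete intersections (lci) the two kinds are closely tied. Links of isolated lci singularities are highly connected \cite{Ham71}, and the Du Bois invariants control the cohomology that remains in the middle degrees \cite{Ste97, FL24, CDM24}. The proofs use the Milnor fibre or the minimal exponent, so they depend on the lci hypothesis.

The vanishing of the coherent invariants defines the higher Du Bois singularities \cite{MOPW23, JKSY22, SVV23, Kov25}, which Ning and Nugent extended to pairs \cite{NN25}. Beyond the lci case, the strict version of this condition has recently become prominent. It deforms and satisfies base change \cite{Nin26}, and it has examples that are not lci \cite{KPR26}. Much less is known about what it says of the singularity itself. Bounds on local cohomology are available under higher \emph{rational} hypotheses \cite{Hia25}, but these contain a topological condition from the start. The pre-$m$-Du Bois condition holds for all toric varieties and all $m$, so by itself it gives no Lefschetz theorem that improves with $m$.

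In this paper we show that the coherent invariants bound the topological ones at every singular point.

For a point $x$ of a reduced scheme $X$ of finite type over $\C$, put
\[
b^{p,q}=\length\, h^q\bigl(\Cone(\Omega^p_X\to\uO^p_X)\bigr)_x\ \in\ \mathbb N\cup\{\infty\},\qquad q\ge-1 .
\]
For $q\ge1$ these are Steenbrink's Du Bois invariants. The number $b^{p,0}$ measures the cokernel of $\Omega^p_X\to h^0(\uO^p_X)$, and $b^{p,-1}$ measures the torsion of $\Omega^p_X$. Let $L$ be the link of $x$ and $\cL$ its complex link, that is, the Milnor fibre of a general linear function. Write $\tb_i$ for reduced Betti numbers and $\ell^{p,q}=\dim\Gr^p_F\widetilde H^{p+q}(L,\C)$. Our main result is the following.

\begin{mythm}{\ref{thm-main}}
Let $x$ be a non-isolated point of $X$. Then for every $i\ge0$,
\[
\tb_i(\cL)\le\sum_{\substack{p+q=i\\ q\ge-1}}b^{p,q}
\qquad\text{and}\qquad
\tb_i(\cL)\le \ell^{0,i}+\sum_{\substack{p+q=i\\ q\ge0}}b^{p,q}.
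\]
\end{mythm}

Nothing is assumed about the singularity, and only invariants of total degree $i$ occur. For an isolated lci singularity of dimension $n$ the first sum vanishes for $i\le n-2$, and we recover Hamm's connectivity theorem with rational coefficients. For arbitrary isolated singularities we obtain a bound on the link invariants in terms of the $b^{p,q}$ (Corollary \ref{cor-isolated}).

The second inequality is a special case of one for pairs.

\begin{mythm}{\ref{thm-pair}}
Let $(X,\Sigma)$ be a pair with $X\setminus\Sigma$ smooth and dense, and let $x\in\Sigma$. Then for every $i\ge0$,
\[
\dim H^i(\cL,\cL\cap\Sigma)\le\dim\Gr^0_FH^i(L,L\cap\Sigma)+\sum_{\substack{p+q=i\\ q\ge0}}b^{p,q}(X,\Sigma).
\]
\end{mythm}

Ning and Nugent observed that a smooth variety and a $1$-Du Bois subvariety need not form a pre-$1$-Du Bois pair \cite[\S4.1]{NN25}. The inequality shows that failures of this kind can be forced by topology alone: the condition on the pair has topological content that the conditions on its two members lack.

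Our first application concerns the local cohomological dimension of a subvariety $X$ of a smooth $N$-fold $P$. In positive characteristic, Peskine and Szpiro \cite{PS73} proved that $\depth X\ge t$ implies $\lcd(P,X)\le N-t$. In characteristic zero this is true for $t\le3$ by Varbaro \cite{Var13} and Dao--Takagi \cite{DT16}, and false for $t=4$. The higher Du Bois condition on the pair restores it.

\begin{mythm}{\ref{thm-PS}}
If $(P,X)$ is a pre-$m$-Du Bois pair, then
\[
\min\{N-\lcd(P,X),\,m+2\}=\min\{\depth X,\,m+2\}.
\]
\end{mythm}

For strict-$m$-Du Bois singularities, depth becomes part of the conclusion.

\begin{mythm}{\ref{thm-strict}}
Let $X$ be connected of dimension $n$ and strict-$m$-Du Bois, with $m\ge1$.
\begin{enumerate}
\item $X$ is normal and satisfies Serre's condition $S_{m+1}$.
\item If $X$ is closed in a smooth $N$-fold $P$, then $\dim\Supp\cH^{N-j}_X(\OO_P)\le j-m-1$ for all $j<n$.
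\item If $n>m$, every link satisfies $\widetilde H^i(L,\Q)=0$ for $i<m$, and $H^m(L,\Q)$ is of Hodge type $(0,0)$. The latter group vanishes if $\depth\OO_{X,x}\ge m+2$.
\item If $n>m$ and $X$ is projective, then $H^i(X,H;\Q)=0$ for $i\le m$ and every effective ample divisor $H$.
\end{enumerate}
\end{mythm}

It follows that a $K_k$-regular affine variety satisfies $S_k$ for all $k\ge2$ (Corollary \ref{cor-K}). The case $k=2$ is the theorem of Haesemeyer and Weibel \cite{HW25} that $K_2$-regular rings are normal.

The proof of the main inequality compares two lattices in the twisted de Rham cohomology of a general linear function. One is spanned by Du Bois forms and the other by K\"ahler forms. Lattices of this kind go back to Brieskorn, and we handle them through Saito's induced $\sD$-modules \cite{Sai89}. The exact Koszul complex of Lemma \ref{lem-koszul} is modelled on the Skoda complex of Ein and Lazarsfeld \cite{EL99}. The method sees only rational cohomology. The ranges $m+2$ in Theorem \ref{thm-PS} and $i\le m$ in Theorem \ref{thm-strict}(3) are optimal for $m=1$ (Example \ref{ex-segre}). We do not know whether they are optimal for larger $m$.

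\section{Preliminaries}

A \emph{variety} is a reduced separated scheme of finite type over $\C$, possibly reducible, and points are closed points. A \emph{pair} $(X,\Sigma)$ is a variety together with a closed subvariety. Cohomology has complex coefficients unless stated otherwise.

\begin{definition}\label{def-inv}
The graded pieces of the Du Bois complex of a pair sit in exact triangles
$\uO^p_{X,\Sigma}\to\uO^p_X\to\uO^p_\Sigma\xrightarrow{+1}$.
The sheaf $\tO^p_X=h^0(\uO^p_X)$ is torsion free and agrees with $\Omega^p_X$ on the smooth locus \cite{HJ14}. As in \cite[\S4]{NN25}, let $\Omega^p_{X,\Sigma}\subseteq\Omega^p_X$ consist of the forms whose restriction to $\Sigma$ is torsion. It maps naturally to $\uO^p_{X,\Sigma}$. For $x\in X$ we set
\[
\sC^p_{X,\Sigma}=\Cone(\Omega^p_{X,\Sigma}\to\uO^p_{X,\Sigma}),\qquad
b^{p,q}(X,\Sigma)=\length\,h^q(\sC^p_{X,\Sigma})_x .
\]
We drop $\Sigma$ when it is empty. The pair is \emph{pre-$m$-Du Bois} if $h^q(\uO^p_{X,\Sigma})=0$ for $q>0$ and $p\le m$. It is \emph{strict-$m$-Du Bois} if $\sC^p_{X,\Sigma}\simeq0$ for $p\le m$.
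\end{definition}

\begin{notation}
Near $x$, embed $X$ in $\A^N$ with $x=0$. For a small ball $B$ around $0$, a general linear function $g$ and a very small $\tau\ne0$, put
\[
L=X\cap\partial B,\qquad \cL=X\cap B\cap g^{-1}(\tau).
\]
The complex link $\cL$ is empty exactly when $x$ is an isolated point of $X$, and we set $\tb_{-1}(\emptyset)=1$. If $x\in\Sigma$ and $u\colon U=X\setminus\Sigma\to X$ is the inclusion, then
\[
\widetilde H^i(L)=H^{i+1}_x(X,\C),\qquad H^i(L,L\cap\Sigma)=H^{i+1}_x(X,u_!\C_U).
\]
These groups carry mixed Hodge structures whose types $(a,b)$ satisfy $a,b\ge0$.

We write $\pH^j$ for perverse cohomology. If $X$ is closed in a smooth $N$-fold $P$, the Riemann--Hilbert correspondence matches the local cohomology sheaf $\cH^{N-j}_X(\OO_P)$ with the Verdier dual of $\pH^j(\C_X)$. So the two have the same support. The largest $q$ with $\cH^q_X(\OO_P)\neq0$ is $\lcd(P,X)$. Finally, $\depth X$ is the minimum of $\depth\OO_{X,x}$ over all points.
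\end{notation}

We record two facts for later use.

\begin{lemma}\label{lem-ambient}
Let $X$ be a nowhere dense closed subvariety of a smooth variety $P$. Then $h^0(\uO^p_{P,X})=\Omega^p_{P,X}$, and $h^{q+1}(\uO^p_{P,X})\cong h^q(\sC^p_X)$ for $q\ge0$. In particular, $(P,X)$ is pre-$m$-Du Bois if and only if $h^q(\sC^p_X)=0$ for $p\le m$ and $q\ge0$.
\end{lemma}

\begin{proof}
The defining triangle gives an exact sequence
\[
0\to h^0(\uO^p_{P,X})\to\Omega^p_P\to\tO^p_X\to h^1(\uO^p_{P,X})\to0
\]
and isomorphisms $h^q(\uO^p_X)\cong h^{q+1}(\uO^p_{P,X})$ for $q\ge1$. The middle map is the surjection onto $\Omega^p_X$ followed by $\Omega^p_X\to\tO^p_X$, whose kernel is the torsion.
\end{proof}

\begin{lemma}\label{lem-morse}
For a bounded constructible complex $F$ on $\A^N$, let $\mu^j(F)$ be the multiplicity of $T^*_0\A^N$ in the characteristic cycle of $\pH^j(F)$.
\begin{enumerate}
\item We have $\mu^j(\C_X)=\tb_{j-1}(\cL)$. If $x\in\Sigma$, then $\mu^j(u_!\C_U)=\dim H^{j-1}(\cL,\cL\cap\Sigma)$.
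\item If $\pH^k(F)$ vanishes on a punctured neighbourhood of $0$ for all $k<j$, then $\dim H^j_0(\A^N,F)\le\mu^j(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For general $g$, the functor $F\mapsto R\Gamma(B,B\cap g^{-1}(\tau);F)$ is exact for the perverse $t$-structure. On a perverse sheaf its dimension is the multiplicity of $T_0^*\A^N$ \cite{Gin86, KS90}. This gives (1).

For (2), use the spectral sequence $H^a_0(\pH^kF)\Rightarrow H^{a+k}_0(F)$. Its terms vanish for $a<0$, and also for $a>0$ when $k<j$. So $H^j_0(F)$ is a subquotient of $H^0_0(\pH^jF)$. This is the largest subobject of $\pH^jF$ supported at $0$, so its dimension is at most $\mu^j(F)$.
\end{proof}

\section{The Twisted de Rham Complex of a Pair}

\begin{notation}\label{not-res}
Let $X\subseteq\A^N$ be closed, with coordinates $x_1,\dots,x_N$. Let $x=0$ lie in $\Sigma$, and assume that $U=X\setminus\Sigma$ is smooth and dense. Choose a log resolution $\pi\colon Y\to X$ of $\Sigma$ and $\fm_x$ that is an isomorphism over $U$. We may take $\pi$ to be the blow-up of an ideal $J$ with zero set $\Sigma$. Put
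\begin{gather*}
D=\pi^{-1}(\Sigma)_{\rm red},\qquad J\OO_Y=\OO_Y(-A),\qquad \fm_x\OO_Y=\OO_Y(-Z),\\
E=Z_{\rm red},\qquad D'=D-E .
\end{gather*}
Then $D$ is an snc divisor, $A$ has support $D$, and $-A$ is $\pi$-ample. Setting
\[
\sF^p=\Omega^p_Y(\log D)(-D),
\]
we have $R\pi_*\sF^p\simeq\uO^p_{X,\Sigma}$ \cite[\S6]{Kol13}.

Introduce variables $\xi_1,\dots,\xi_N$ and write $M[\xi]=M\otimes_\C\C[\xi_1,\dots,\xi_N]$. Let $\theta$ denote the form $\sum\xi_i\,dx_i$, and also wedge product with it. Let $R=\C[x_1,\dots,x_N][\xi]$ and $\fp=(x_1,\dots,x_N)R$, so that $\fp$ is the generic point of $T^*_0\A^N$. For an $R$-module $M$ put
\[
e(M)=\length_{R_\fp}M_\fp .
\]
For a $\C[x_1,\dots,x_N]$-module $M$, the number $e(M[\xi])$ is the length of the localization of $M$ at $0$.

Let $C^\bullet$ be the total \v Cech complex of $\sF^\bullet$ for a finite affine cover of $Y$. We choose signs so that the \v Cech differential $\delta$ anticommutes with $d$ and $\theta$. Suppose that $\sK^p\subseteq\pi_*\sF^p$ are coherent subsheaves, with $\sK^\bullet$ stable under wedge product with every $dx_i$. We put $K^\bullet=\Gamma(X,\sK^\bullet)\subseteq C^\bullet$ and consider the $R$-linear maps
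\[
\rho^j\colon H^j(K[\xi],\theta)\longrightarrow H^j(C[\xi],\delta+\theta).
\]
We call $\sK^\bullet$ \emph{admissible} if it is also stable under $d$ and equals $\pi_*\sF^\bullet$ over $U$.
\end{notation}

We will see that K\"ahler forms are almost invisible for the differential $\theta$, while they represent every class for the differential $d+\theta$. The first assertion rests on the following lemma.

If $z$ is a local equation of $Z$ and $x_i=zh_i$, then $dx_i=z(h_i\,d\log z+dh_i)$. So each $dx_i$ is a section of $\Omega^1_Y(\log D)(-Z)$. Therefore, for $k\ge0$, the sheaves
\[
\sA^p_k=\Omega^p_Y(\log D)\bigl(-(p+k)Z-D'\bigr)
\]
give a complex $(\sA_k^\bullet[\xi],\theta)$.

\begin{lemma}\label{lem-koszul}
For all $j$ and $k$ we have $\HH^j(Y,\sA^\bullet_k[\xi])_\fp=0$.
\end{lemma}

\begin{proof}
View the complex on $Y\times\A^N_\xi$. Up to a line bundle, it is the Koszul complex of the section $\theta$ of the vector bundle $\Omega^1_Y(\log D)(-Z)$. So it is exact away from the zero locus of $\theta$. Since $\pi$ is proper, it suffices to show that for general $\xi$ the section $dg$, with $g=\sum\xi_ix_i$, has no zero on $E$.

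The $x_i$ generate $\OO_Y(-Z)$. By Bertini's theorem, the zero divisor of $g$, viewed as a section of $\OO_Y(-Z)$, is transverse to every stratum of $D$. Near $y\in E$ write $g=zh$. Then
\[
dg/z=h\,d\log z+dh .
\]
If $h(y)\neq0$, take a component of $E$ through $y$, with coefficient $a>0$ in $Z$. The residue of $dg/z$ along it has value $a\,h(y)\ne0$ at $y$. If $h(y)=0$, then $dg/z$ equals $dh$ in the fibre of $\Omega^1_Y(\log D)$ at $y$. This is nonzero by transversality.
\end{proof}

\begin{corollary}\label{cor-factor}
Let $\sK^\bullet\subseteq\pi_*\sF^\bullet$ be as in Notation \ref{not-res}.
\begin{enumerate}
\item If $\sK^\bullet$ consists of pullbacks of sections of $\Omega_X^\bullet$, then
$e(\im\rho^j)\le\dim H^{j-1}(E,\OO_E(-D'))$.
\item If $\sK^\bullet$ consists of pullbacks of sections of $\fm_x\Omega^\bullet_X$, then $e(\im\rho^j)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
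A section of $\fm_x^k\Omega^p_X$ pulls back into $\Omega_Y^p(\log D)(-(p+k)Z)$. If the pullback also lies in $\sF^p$, then it lies in $\sA^p_k$, because $Z$ and $D'$ have no common component.

In case (2), the map $\rho^j$ thus factors through the hypercohomology of $\sA_1^\bullet[\xi]\subseteq\sF^\bullet[\xi]$, and Lemma \ref{lem-koszul} applies.

In case (1) it factors through that of $\sB^\bullet[\xi]\subseteq\sF^\bullet[\xi]$, where $\sB^0=\OO_Y(-D)$ and $\sB^p=\sA_0^p$ for $p\ge1$. The quotient $\sA_0^\bullet/\sB^\bullet$ is the sheaf $\OO_E(-D')$ in degree zero. So Lemma \ref{lem-koszul} gives
\[
\HH^j(Y,\sB^\bullet[\xi])_\fp\cong H^{j-1}(E,\OO_E(-D'))[\xi]_\fp . \qedhere
\]
\end{proof}

The next proof uses the residue homotopy of Deligne and Esnault--Viehweg, cf.\ \cite[\S2]{EV92}.

\begin{lemma}\label{lem-onto}
If $\sK^\bullet$ is admissible, then
$H^j(K[\xi],d+\theta)\to H^j(C[\xi],\delta+d+\theta)$
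is surjective for all $j$.
\end{lemma}

\begin{proof}
For a divisor $G\ge D$ with support $D$, put $\sF^\bullet_G=\Omega^\bullet_Y(\log D)(-G)$. Let $D_1$ be a component of $D$, with coefficient $a\ge1$ in $G$. Choose local coordinates adapted to $D$ with $D_1=\{t=0\}$, and let $\iota$ be contraction with $t\partial_t$. On $(\sF^\bullet_G/\sF^\bullet_{G+D_1})[\xi]$ we have
\[
d\iota+\iota d=a,\qquad \theta\iota+\iota\theta=\sum\xi_i\,t\partial_t(x_i)=0 .
\]
So this quotient is exact for $d+\theta$. By induction, $\sF^\bullet_{kA}[\xi]\to\sF^\bullet[\xi]$ is a quasi-isomorphism for $d+\theta$, for every $k\ge1$.

For $k\gg0$ the sheaves $\sF^p_{kA}$ have no higher cohomology, since $X$ is affine and $-A$ is $\pi$-ample. Hence every class in the target is represented by a cocycle in $\Gamma(Y,\sF^j_{kA})[\xi]$.

It remains to check that $\pi_*\sF^j_{kA}\subseteq\sK^j$ for $k\gg0$. The module $\bigoplus_{k\ge1}\pi_*\sF^j_{kA}$ is finite over the Rees algebra of $J$. So $\pi_*\sF^j_{kA}\subseteq J^{k-k_0}\pi_*\sF^j$ for some $k_0$ and all $k\ge k_0$. A power of $J$ kills $\pi_*\sF^j/\sK^j$, because this sheaf is supported on $\Sigma$.
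\end{proof}

Finally we identify the bound in Corollary \ref{cor-factor}(1). Both parts of the next lemma are consequences of standard results.

\begin{lemma}\label{lem-hodge}
We have $H^i(E,\OO_E(-D'))\cong\Gr^0_FH^i(L,L\cap\Sigma)$, and this space embeds in $H^{i+1}_x(\uO^0_{X,\Sigma})$.
\end{lemma}

\begin{proof}
Let $v\colon U\to Y$, $w\colon Y\setminus E\to Y$ and $\kappa\colon E\to Y$ be the inclusions. Consider the triangle of complexes of mixed Hodge modules
\[
\kappa_*\kappa^!v_!\Q_U\to v_!\Q_U\to w_*w^*v_!\Q_U\xrightarrow{+1}.
\]
The filtered de Rham complexes of the last two terms are $\Omega_Y^\bullet(\log D)(-D)$ and $\Omega_Y^\bullet(\log D)(-D')$, with the stupid filtrations \cite[\S3.11]{Sai90}. So $\Gr^0_F$ of the de Rham complex of the first term is $\OO_E(-D')[-1]$. The cohomology of the first term is $H^\bullet_x(X,u_!\Q_U)$. Since $E$ is proper, strictness of the Hodge filtration gives the isomorphism.

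For the embedding we use the torsion-freeness theorem of Koll\'ar, Ambro and Fujino \cite[Theorem 6.3]{Fuj11}. It says that the support of a nonzero local section of $R^k\pi_*\omega_Y(D')$ contains the image of a stratum of $(Y,D')$. No such stratum lies in $E$, because $D'+E$ is snc. So $R^k\pi_*\omega_Y(D')$ has no nonzero section supported at $x$. The sequence
\[
0\to\omega_Y(D')\to\omega_Y(D)\to\omega_E(D')\to0
\]
therefore gives surjections $R^k\pi_*\omega_Y(D)\to H^k(E,\omega_E(D'))$ for all $k$. By Grothendieck duality and local duality, the maps
$H^i(E,\OO_E(-D'))\to H^{i+1}_x(R\pi_*\OO_Y(-D))$
are injective.
\end{proof}

\begin{corollary}\label{cor-depth}
Let $x$ be a point of any variety $X$. If $\ell^{0,i}\neq0$, then $H^{i+1}_x(\OO_X)\ne0$.
\end{corollary}

\begin{proof}
Embed a neighbourhood of $x$ as a nowhere dense closed subvariety of $P=\A^N$, with $N>i+2$. Then
\[
\widetilde H^i(L)\cong H^{i+1}(\partial B,L),\qquad
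H^{i+1}_x(\uO^0_X)\cong H^{i+2}_x(\uO^0_{P,X}),
\]
the first as mixed Hodge structures. Lemma \ref{lem-hodge} for the pair $(P,X)$ shows that $H^{i+1}_x(\uO^0_X)\neq0$. By the Kov\'acs--Schwede injectivity theorem \cite{KS16}, this group is a quotient of $H^{i+1}_x(\OO_X)$.
\end{proof}

\section{Hyperplane Sections}

In this section $X$ is a closed subvariety of $\A^N$. A \emph{general slice} of $X$ is its intersection with finitely many general affine hyperplanes. The Bertini theorem of \cite{SVV23} holds one total degree at a time.

\begin{lemma}\label{lem-bertini}
Fix $i\ge0$ and $\varepsilon\in\{-1,0\}$. Suppose that $h^q(\sC^p_X)=0$ whenever $p+q=i$ and $q\ge\varepsilon$. Then the same holds for every general slice of $X$.
\end{lemma}

\begin{proof}
It is enough to treat one general hyperplane section $H$. It is reduced, and its equation is a nonzerodivisor on all the sheaves $h^q(\uO^p_X)$ and $h^q(\sC^p_X)$. By \cite[Lemma 3.2]{SVV23} there are exact triangles
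\[
\uO^{p-1}_H\to\uO^p_X\otimes^L\OO_H\to\uO^p_H\xrightarrow{+1},
\]
where we have trivialized $\OO_H(-H)$. They come from the conormal sequences on a hyperresolution, so they are compatible with the right exact sequences $\Omega^{p-1}_H\to\Omega^p_X|_H\to\Omega^p_H\to0$. In particular we have exact sequences
\[
h^q(\uO^p_X)|_H\to h^q(\uO^p_H)\to h^{q+1}(\uO^{p-1}_H).
\]
Induction on $p$ gives $h^{i-p}(\uO^p_H)=0$ for $p<i$. Then $\tO^i_X|_H\to\tO^i_H$ is surjective, and hence so is $\Omega^i_H\to\tO^i_H$. This settles $q\ge0$.

If $\varepsilon=-1$, consider the diagram with exact rows
\[
\begin{array}{ccccccccc}
&&\Omega^i_H&\to&\Omega^{i+1}_X|_H&\to&\Omega^{i+1}_H&\to&0\\
&&\downarrow&&\downarrow&&\downarrow&&\\
0&\to&\tO^i_H&\to&\tO^{i+1}_X|_H&\to&\tO^{i+1}_H&&
\end{array}
\]
The left vertical map is surjective. The middle one is injective, by the hypothesis and the choice of $H$. By the snake lemma the right one is injective.
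\end{proof}

\begin{lemma}\label{lem-slice}
Let $S$ be an irreducible component of the support of $\pH^j(\C_X)$, of dimension $s$. Let $X'$ be a general slice by $s$ hyperplanes and let $x\in S\cap X'$. Then the complex link $\cL'$ of $X'$ at $x$ has $\tb_{j-s-1}(\cL')\ne0$.
\end{lemma}

\begin{proof}
General hyperplanes are transverse to a Whitney stratification of $X$, so
$\pH^{j-s}(\C_{X'})=\pH^j(\C_X)|_{X'}[-s]$.
Near $x$ this is a nonzero sheaf supported at $x$. Now apply Lemma \ref{lem-morse}(1).
\end{proof}

\section{The Main Inequality and Applications}

\begin{theorem}\label{thm-main}
Let $x$ be a non-isolated point of a variety $X$. Then for every $i\ge0$,
\begin{align}
\tb_i(\cL)&\le\sum_{p+q=i,\ q\ge-1}b^{p,q},\label{eq-first}\\
\tb_i(\cL)&\le\ell^{0,i}+\sum_{p+q=i,\ q\ge0}b^{p,q}.\label{eq-second}
\end{align}
\end{theorem}

\begin{theorem}\label{thm-pair}
Let $(X,\Sigma)$ be a pair with $X\setminus\Sigma$ smooth and dense, and let $x\in\Sigma$. Then for every $i\ge0$,
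\[
\dim H^i(\cL,\cL\cap\Sigma)\le\dim\Gr^0_FH^i(L,L\cap\Sigma)+\sum_{p+q=i,\ q\ge0}b^{p,q}(X,\Sigma).
\]
\end{theorem}

Both theorems are proved in Appendix \ref{app}.

\begin{example}
(1) At a node of a curve, $\tb_0(\cL)=b^{1,-1}=\ell^{0,0}=1$ and $b^{0,0}=0$. Both inequalities are equalities, and neither the torsion term nor the term $\ell^{0,i}$ can be dropped.

(2) Let $X=\A^2/\mu_d$ be the cone over the rational normal curve of degree $d$. Then $\cL$ is homotopy equivalent to $\PP^1$ minus $d$ points, and $\ell^{0,1}=b^{0,1}=0$. The sheaf $\tO^1_X$ consists of the invariant $1$-forms. Those of degree $d$ span a space of dimension $2d$, in which the K\"ahler forms have dimension $d+1$. Those of higher degree are all K\"ahler. So $b^{1,0}=d-1=\tb_1(\cL)$, and \eqref{eq-second} is an equality for $i=1$.

(3) At an isolated lci singularity of dimension $n$ we have $b^{p,q}=0$ for $p+q\le n-2$ \cite{Gre75, Ste97}. So \eqref{eq-first} gives $\tb_i(\cL)=0$ for $i\le n-2$, which is the range of Hamm's theorem.
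\end{example}

For isolated lci singularities, link invariants and Du Bois invariants are compared in \cite{Ste97, FL24}. The next result needs no lci hypothesis.

\begin{corollary}\label{cor-isolated}
Let $x$ be an isolated singularity of a variety of pure dimension $n$. Then for $0\le i\le n-1$,
\[
\sum_{p\ge1}\ell^{p,i-p}\le\sum_{p=0}^{i}b^{p,i-p}.
\]
\end{corollary}

\begin{proof}
For $k<n$ the sheaf $\pH^k(\C_X)$ vanishes on the smooth locus. Lemma \ref{lem-morse} therefore gives $\dim\widetilde H^i(L)\le\tb_i(\cL)$ for $i\le n-1$. Combine this with \eqref{eq-second} and subtract $\ell^{0,i}$.
\end{proof}

We turn to local cohomology. We will use the following theorem of Ma, Schwede and Shimomoto \cite{MSS17}, see also \cite{MP22}. If $X$ is Du Bois and closed in a smooth variety $P$, then the natural maps
\begin{equation}\label{eq-MSS}
\mathcal Ext^q_{\OO_P}(\OO_X,\OO_P)\to\cH^q_X(\OO_P)
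\end{equation}
are injective for all $q$.

\begin{theorem}\label{thm-PS}
Let $X$ be a nowhere dense closed subvariety of a smooth $N$-fold $P$. Suppose that $h^q(\sC^p_X)=0$ whenever $p+q\le m$ and $q\ge0$. If $t\le m+2$ and $\depth X\ge t$, then $\lcd(P,X)\le N-t$. In particular, if $(P,X)$ is a pre-$m$-Du Bois pair, then
\[
\min\{N-\lcd(P,X),\,m+2\}=\min\{\depth X,\,m+2\}.
\]
\end{theorem}

\begin{proof}
We may assume that $X$ is affine. Suppose that $\pH^j(\C_X)\neq0$ for some $j<t$. Take $s$, $X'$ and $x$ as in Lemma \ref{lem-slice} and put $i=j-s-1$. Then $\tb_i(\cL')\ne0$, so $i\ge-1$. Moreover
\[
\depth\OO_{X',x}\ge t-s\ge i+2 .
\]
In particular $x$ is not an isolated point of $X'$, so $i\ge0$. Also $i\le t-2\le m$. By Lemma \ref{lem-bertini}, the sum in \eqref{eq-second} vanishes for $X'$. Hence $\ell^{0,i}\neq0$, and Corollary \ref{cor-depth} gives $H^{i+1}_x(\OO_{X'})\neq0$. This contradicts the bound on the depth, and proves the first claim.

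If $(P,X)$ is pre-$m$-Du Bois, then by Lemma \ref{lem-ambient} the hypothesis holds and $X$ is Du Bois. The opposite inequality $N-\lcd(P,X)\le\depth X$ then follows from \eqref{eq-MSS}.
\end{proof}

\begin{theorem}\label{thm-strict}
Let $X$ be connected of dimension $n$ and strict-$m$-Du Bois, with $m\ge1$.
\begin{enumerate}
\item $X$ is normal and satisfies Serre's condition $S_{m+1}$.
\item If $X$ is closed in a smooth $N$-fold $P$, then $\dim\Supp\cH^{N-j}_X(\OO_P)\le j-m-1$ for all $j<n$. A negative bound means that the sheaf is zero.
\item If $n>m$, every link satisfies $\widetilde H^i(L,\Q)=0$ for $i<m$, and $H^m(L,\Q)$ is of Hodge type $(0,0)$. The latter group vanishes if $\depth\OO_{X,x}\ge m+2$.
\item If $n>m$ and $X$ is projective, then $H^i(X,H;\Q)=0$ for $i\le m$ and every effective ample divisor $H$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the local assertions we may take $X$ affine. By Lemma \ref{lem-bertini} and \eqref{eq-first}, at every non-isolated point of every general slice of $X$ we have
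\begin{equation}\label{eq-conn}
\tb_i(\cL')=0\qquad\text{for all }i<m .
\end{equation}
In particular these complex links are connected.

We first prove normality. Suppose that the constructible set of points where $X$ has several analytic branches is nonempty. Let $S$ be a component of its closure, of dimension $s$. Let $X'$ be a general slice by $s$ hyperplanes, and let $x\in S\cap X'$. Then $x$ is a general point of $S$. So $X$ has at least two branches at $x$, each of dimension greater than $s$, and any two of them meet only inside $S$. Their intersections with $X'$ have positive dimension and meet only at $x$. Hence $\cL'$ is disconnected, a contradiction. So the normalization of $X$ is bijective. Du Bois singularities are seminormal, so $X$ is normal. In particular it has pure dimension $n$.

Next let $j<n$, and let $S$ be a component of the support of $\pH^j(\C_X)$, of dimension $s$. Then $S$ lies in the singular locus, so $s<n$, and the slice in Lemma \ref{lem-slice} has no isolated points. That lemma and \eqref{eq-conn} give $j-s-1\ge m$. Thus
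\begin{equation}\label{eq-supp}
\dim\Supp\pH^j(\C_X)\le j-m-1\qquad\text{for all }j<n,
\end{equation}
which proves (2). By \eqref{eq-MSS}, the same bound holds for the support of $\mathcal Ext^{N-j}(\OO_X,\OO_P)$. For an equidimensional scheme, this is equivalent to $S_{m+1}$ by local duality. This completes (1).

Now assume $n>m$. By \eqref{eq-supp} we have $\pH^j(\C_X)=0$ for $j\le m$. Statement (4) follows from Artin vanishing on the affine variety $X\setminus H$. Also $H^j_x(X,\C)=0$ for $j\le m$, which is the first claim of (3). Lemma \ref{lem-morse} and \eqref{eq-second} give
\[
\dim H^m(L)\le\tb_m(\cL)\le\ell^{0,m}=\dim\Gr^0_FH^m(L).
\]
So $F^1H^m(L)=0$, and by Hodge symmetry only the type $(0,0)$ occurs. The last claim of (3) follows from Corollary \ref{cor-depth}.
\end{proof}

Recall that $X$ is \emph{$K_k$-regular} if $K_k(X)\to K_k(X\times\A^r)$ is an isomorphism for all $r$. An affine $K_k$-regular variety is strict-$(k-1)$-Du Bois by \cite{HW25}; see also \cite{She25}. We obtain the following.

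\begin{corollary}\label{cor-K}
A $K_k$-regular complex affine variety with $k\ge2$ satisfies Serre's condition $S_k$. At each point where its dimension is at least $k$, the link has $\widetilde H^i(L,\Q)=0$ for $i\le k-2$. \hfill\qedsymbol
\end{corollary}

\begin{example}\label{ex-segre}
Let $X\subset\A^6$ be the variety of $2\times3$ matrices of rank at most one. It is Cohen--Macaulay of dimension $4$, and it is strict-$1$-Du Bois by \cite[Theorem A]{KPR26}. Its link is a circle bundle over $\PP^1\times\PP^2$, with $H^2(L,\Q)=\Q(-1)$. Hence $\lcd(\A^6,X)=3$. So for $m=1$ the bound $m+2$ in Theorem \ref{thm-PS} cannot be raised, and Theorem \ref{thm-strict}(3) does not extend to degree $m+1$. The class in $H^2(L)$ also gives a topological reason why $X$ is not strict-$2$-Du Bois, a fact found by direct computation in \cite{KPR26}.
\end{example}

\appendix
\section{Proof of the Main Inequality}\label{app}

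We use Notation \ref{not-res}. By Corollary \ref{cor-factor}, K\"ahler forms contribute little to the cohomology of $\theta$. By Lemma \ref{lem-onto}, they generate the cohomology of $d+\theta$. We join these two differentials by a parameter $\hbar$, and count the torsion that has to appear at $\hbar=0$.

\begin{proposition}\label{prop-count}
Let $\sK^\bullet$ be admissible and put $\sQ^p=\Cone(\sK^p\to R\pi_*\sF^p)$. Then for every $j$,
\[
\dim H^{j-1}(\cL,\cL\cap\Sigma)\le e(\im\rho^j)+\sum_{p+q=j-1}\length\,h^q(\sQ^p)_x .
\]
\end{proposition}

\begin{proof}
Call the sum $\beta$. We may assume that it is finite.

\emph{Step 1: the two lattices.}
Let $W$ be the $\C[\hbar]$-algebra generated by $y_1,\dots,y_N$ and $\xi_1,\dots,\xi_N$, where $[y_i,\xi_i]=\hbar$ and all other pairs of generators commute. Grade it by $\deg y_i=0$ and $\deg\xi_i=\deg\hbar=1$. It is the Rees algebra of the Weyl algebra for the order filtration. It is Noetherian, and $W/\hbar W=R$.

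If $M$ is a $\C[x_1,\dots,x_N]$-module, then $M[\xi,\hbar]$ is a graded $W$-module through
\[
y_i=x_i+\hbar\,\partial/\partial\xi_i .
\]
It is finitely generated if $M$ is. Equip $C[\xi,\hbar]$ with the differential
\[
\nabla=\delta+\hbar d+\theta .
\]
Since $[\hbar d,x_i]=\hbar\,dx_i$ and $[\theta,\hbar\,\partial/\partial\xi_i]=-\hbar\,dx_i$, the differential $\nabla$ is $W$-linear. It preserves the grading if $p$-forms are given degree $-p$. As $\sK^\bullet$ is admissible, $K[\xi,\hbar]$ is a subcomplex. Put
\[
G=H^j(C[\xi,\hbar],\nabla),\qquad
T=\operatorname{coker}\bigl(H^j(K[\xi,\hbar],\nabla)\to G\bigr).
\]
The filtration by degree of forms gives a spectral sequence with $E_1$-terms $H^q(Y,\sF^p)[\xi,\hbar]$. So $G$ and $T$ are finitely generated graded $W$-modules.

\emph{Step 2: setting $\hbar=1$.}
Multiplication by $\hbar-1$ is injective on every graded $W$-module. Therefore
\[
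\cM:=G/(\hbar-1)G=H^j(C[\xi],\delta+d+\theta),
\]
and likewise for $K$. Lemma \ref{lem-onto} now says that $T/(\hbar-1)T=0$. Since $T$ is graded and finitely generated, it is killed by a power of $\hbar$.

Next we identify $\cM$. The induced complex $\sF^\bullet\otimes_{\OO_Y}\sD_Y$ represents the regular holonomic complex that corresponds to the extension by zero of $\C_U$ to $Y$ \cite[\S3.11]{Sai90}. Its direct image under $f\colon Y\to\A^N$ is
\[
Rf_*\bigl(\sF^\bullet\otimes_{f^{-1}\OO}f^{-1}\sD_{\A^N}\bigr),
\]
with differential $d+\sum dx_i\otimes\partial_{x_i}$ \cite{Sai89}. If we write $\xi_i$ for $\partial_{x_i}$, this is the complex $(C[\xi],\delta+d+\theta)$, and $y_i$ acts as right multiplication by $x_i$. So $\cM$ is the regular holonomic right $\sD$-module corresponding to $\pH^j(u_!\C_U)$.

Let $\overline G$ be the quotient of $G$ by its $\hbar$-torsion. It is the Rees module of a good filtration on $\cM$. Hence $e(\overline G/\hbar\overline G)$ is the multiplicity of $T^*_0\A^N$ in the characteristic cycle of $\cM$. By Lemma \ref{lem-morse}(1),
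\begin{equation}\label{eq-A1}
\dim H^{j-1}(\cL,\cL\cap\Sigma)=e(\overline G/\hbar\overline G)\le e(G/\hbar G).
\end{equation}

\emph{Step 3: setting $\hbar=0$.}
The long exact sequence for multiplication by $\hbar$ embeds $G/\hbar G$ in $H^j(C[\xi],\delta+\theta)$. Under this embedding, classes coming from $K[\xi,\hbar]$ land in $\im\rho^j$. The quotient of $G/\hbar G$ by these classes is $T/\hbar T$. So
\begin{equation}\label{eq-A2}
e(G/\hbar G)\le e(\im\rho^j)+e(T/\hbar T).
\end{equation}

Let $Q=C/K$, and let $T_0$ be the kernel of $\hbar$ on $T$. The module $T$ embeds in $H^j(Q[\xi,\hbar],\nabla)$. By the exact sequence
\[
0\to Q[\xi,\hbar]\xrightarrow{\ \hbar\ }Q[\xi,\hbar]\to Q[\xi]\to0,
\]
the kernel of $\hbar$ on $H^j(Q[\xi,\hbar],\nabla)$ is a quotient of $H^{j-1}(Q[\xi],\delta+\theta)$. Filtering by degree of forms, this last module is an iterated extension of subquotients of the modules $\Gamma(X,h^q(\sQ^p))[\xi]$ with $p+q=j-1$. Hence
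\begin{equation}\label{eq-A3}
e(T_0)\le\beta .
\end{equation}

It remains to compare $T_0$ with $T/\hbar T$. We extend $e$ to $W$-modules killed by a power of $\hbar$. To do so, choose a finite filtration by submodules whose quotients are killed by $\hbar$, and add the values of $e$ on the quotients. By the Schreier refinement theorem the result is independent of the filtration, and it is additive in short exact sequences.

If $\hbar^kT=0$, then filtering $T$ by the kernels of the powers of $\hbar$ gives $e(T)\le k\,e(T_0)<\infty$. Additivity in
\[
0\to T_0\to T\xrightarrow{\ \hbar\ }T\to T/\hbar T\to0
\]
then gives $e(T/\hbar T)=e(T_0)$. Together with \eqref{eq-A1}, \eqref{eq-A2} and \eqref{eq-A3}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pair}]
We may assume that $X$ is affine. Let $\sK^\bullet$ be the image of $\Omega^\bullet_{X,\Sigma}$ in $\pi_*\sF^\bullet$. It is admissible, because $\Omega^\bullet_{X,\Sigma}$ is a differential ideal in $\Omega^\bullet_X$ that equals $\Omega^\bullet_U$ over $U$. We have $h^q(\sQ^p)=h^q(\sC^p_{X,\Sigma})$ for $q\ge0$, and $h^q(\sQ^p)=0$ for $q<0$. By Corollary \ref{cor-factor}(1) and Lemma \ref{lem-hodge},
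\[
e(\im\rho^{i+1})\le\dim\Gr^0_FH^i(L,L\cap\Sigma).
\]
Now apply Proposition \ref{prop-count} with $j=i+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We may assume that $X$ is a nowhere dense closed subvariety of $P=\A^N$, with $x=0$ and $N>i+2$. We work with the pair $(P,X)$. The complex link $\cL_P$ of $P$ is contractible, and the link of $P$ is the sphere $\partial B$. So
\[
H^{i+1}(\cL_P,\cL)\cong\widetilde H^i(\cL),\qquad H^{i+1}(\partial B,L)\cong\widetilde H^i(L),
\]
the second as mixed Hodge structures. By Lemma \ref{lem-ambient}, we have $b^{p,0}(P,X)=0$ and $b^{p,q+1}(P,X)=b^{p,q}(X)$ for $q\ge0$. Thus \eqref{eq-second} is Theorem \ref{thm-pair} for $(P,X)$ in degree $i+1$.

For \eqref{eq-first}, take instead
\[
\sK^\bullet=\ker(\Omega^\bullet_P\to\Omega^\bullet_X)\subseteq\Omega^\bullet_{P,X}=\pi_*\sF^\bullet ,
\]
which is admissible. Now $h^0(\sQ^p)$ is the torsion of $\Omega^p_X$. Together with Lemma \ref{lem-ambient}, this gives $h^{q+1}(\sQ^p)\cong h^q(\sC^p_X)$ for all $q\ge-1$. By Proposition \ref{prop-count} with $j=i+2$, it suffices to show that $e(\im\rho^j)=0$.

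Let $\sK_1^\bullet=\sK^\bullet\cap\fm_x\Omega^\bullet_P$. Let $V_P$ and $V_X$ be the cotangent spaces of $P$ and $X$ at $x$. Since $\Omega^\bullet_X\otimes\C(x)=\bigwedge^\bullet V_X$, we have
\[
\sK^\bullet/\sK_1^\bullet=\ker\Bigl(\textstyle\bigwedge^\bullet V_P\to\bigwedge^\bullet V_X\Bigr).
\]
The point $x$ is not isolated, so $V_X\neq0$. Hence $\theta$ is a nonzero vector in both $V_P\otimes\C(\xi)$ and $V_X\otimes\C(\xi)$. Over $\C(\xi)$, both exterior algebras are therefore exact for $\theta$, and so is the kernel of the surjection between them. It follows that
\[
H^j(K_1[\xi],\theta)_\fp\to H^j(K[\xi],\theta)_\fp
\]
is an isomorphism, where $K_1=\Gamma(P,\sK_1^\bullet)$. Corollary \ref{cor-factor}(2), applied to $\sK_1^\bullet$, now gives $e(\im\rho^j)=0$.
\end{proof}

\begin{thebibliography}{MOPW23}

\bibitem[CDM24]{CDM24} Q. Chen, B. Dirks and M. Musta\c t\u a, \emph{The minimal exponent and $k$-rationality for local complete intersections}, J. \'Ec. polytech. Math. 11 (2024).

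\bibitem[DB81]{DB81} Ph. Du Bois, \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France 109 (1981).

\bibitem[DT16]{DT16} H. Dao and S. Takagi, \emph{On the relationship between depth and cohomological dimension}, Compos. Math. 152 (2016).

\bibitem[EL99]{EL99} L. Ein and R. Lazarsfeld, \emph{A geometric effective Nullstellensatz}, Invent. Math. 137 (1999).

\bibitem[EV92]{EV92} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[FL24]{FL24} R. Friedman and R. Laza, \emph{The higher Du Bois and higher rational properties for isolated singularities}, J. Algebraic Geom. 33 (2024).

\bibitem[Fuj11]{Fuj11} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem[Gin86]{Gin86} V. Ginsburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).

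\bibitem[Gre75]{Gre75} G.-M. Greuel, \emph{Der Gau\ss-Manin-Zusammenhang isolierter Singularit\"aten von vollst\"andigen Durchschnitten}, Math. Ann. 214 (1975).

\bibitem[Ham71]{Ham71} H. Hamm, \emph{Lokale topologische Eigenschaften komplexer R\"aume}, Math. Ann. 191 (1971).

\bibitem[Hia25]{Hia25} S. Hiatt, \emph{Differential forms on varieties with pre-$k$-rational singularities}, arXiv:2509.04382.

\bibitem[HJ14]{HJ14} A. Huber and C. J\"order, \emph{Differential forms in the h-topology}, Algebr. Geom. 1 (2014).

\bibitem[HW25]{HW25} C. Haesemeyer and C. Weibel, \emph{$K_2$-regularity and normality}, preprint, 2025.

\bibitem[JKSY22]{JKSY22} S.-J. Jung, I.-K. Kim, M. Saito and Y. Yoon, \emph{Higher Du Bois singularities of hypersurfaces}, Proc. Lond. Math. Soc. 125 (2022).

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

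\bibitem[Kov25]{Kov25} S. Kov\'acs, \emph{Complexes of differential forms and singularities: the injectivity theorem}, arXiv:2505.09912.

\bibitem[KPR26]{KPR26} H. Kim, M. Perlman and D. Raychaudhury, \emph{Higher Du Bois singularities for determinantal varieties}, arXiv:2612.02858.

\bibitem[KS90]{KS90} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KS16]{KS16} S. Kov\'acs and K. Schwede, \emph{Du Bois singularities deform}, Adv. Stud. Pure Math. 70 (2016).

\bibitem[MOPW23]{MOPW23} M. Musta\c t\u a, S. Olano, M. Popa and J. Witaszek, \emph{The Du Bois complex of a hypersurface and the minimal exponent}, Duke Math. J. 172 (2023).

\bibitem[MP22]{MP22} M. Musta\c t\u a and M. Popa, \emph{Hodge filtration on local cohomology, Du Bois complex and local cohomological dimension}, Forum Math. Pi 10 (2022).

\bibitem[MSS17]{MSS17} L. Ma, K. Schwede and K. Shimomoto, \emph{Local cohomology of Du Bois singularities and applications to deformations in families}, Compos. Math. 153 (2017).

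\bibitem[Nin26]{Nin26} H. Ning, \emph{Deformations, local freeness, and base change for higher Du Bois singularities}, arXiv:2608.07849.

\bibitem[NN25]{NN25} H. Ning and B. Nugent, \emph{Higher Du Bois and higher rational pairs}, arXiv:2510.19813.

\bibitem[PS73]{PS73} C. Peskine and L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973).

\bibitem[Sai89]{Sai89} M. Saito, \emph{Induced $\mathcal D$-modules and differential complexes}, Bull. Soc. Math. France 117 (1989).

\bibitem[Sai90]{Sai90} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem[She25]{She25} W. Shen, \emph{On higher Du Bois singularities and $K$-regularity}, arXiv:2504.12402.

\bibitem[Ste97]{Ste97} J. Steenbrink, \emph{Du Bois invariants of isolated complete intersection singularities}, Ann. Inst. Fourier 47 (1997).

\bibitem[SVV23]{SVV23} W. Shen, S. Venkatesh and A. D. Vo, \emph{On $k$-Du Bois and $k$-rational singularities}, arXiv:2306.03977.

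\bibitem[Var13]{Var13} M. Varbaro, \emph{Cohomological and projective dimensions}, Compos. Math. 149 (2013).

\end{thebibliography}

\end{document}
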